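\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Pu}{\mathcal P}
\newcommand{\Mo}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\title[Algebraic orbits of the three-body problem]{On the Algebraic Orbits of the Planar Three-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for generic masses, the homographic solutions of Euler and Lagrange are the only solutions of the planar three-body problem whose configuration describes an algebraic curve. Apart from the motions on a fixed line, they are also the only ones in which each body describes an algebraic curve.
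\end{abstract}

\maketitle

\section{Introduction}

In 1767 and 1772, Euler and Lagrange found the \emph{homographic} solutions of the three-body problem, in which the configuration keeps its shape while each body runs along a conic; see \cite{Wi}. They are still the only solutions known in closed form \cite{Su}. Bruns \cite{Br} showed that there are no algebraic first integrals besides the classical ones, and Poincar\'e \cite{Po}, Tsygvintsev \cite{Ts}, and Boucher and Weil \cite{BW} obtained analytic and meromorphic non-integrability theorems. These results concern the flow as a whole and do not restrict individual orbits. Individual orbits have been studied under a relation prescribed in advance, as in Moeckel's proof of Saari's conjecture for three bodies \cite{Mo}. To our knowledge, it was not known for any choice of positive masses whether there are algebraic orbits other than those of Euler and Lagrange. The difficulty is that no bound for their degree is available.

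Our main theorem answers this question in the plane for generic masses. We say that a solution $(q_1,q_2,q_3)$ has an \emph{algebraic orbit} if $(q_2-q_1,q_3-q_1)$ stays on an algebraic curve of $\R^4$.

\begin{THM}\label{T:main}
For generic masses, a solution of the planar Newtonian three-body problem has an algebraic orbit if and only if it is homographic.
\end{THM}

Nothing is assumed about the dependence on time. Thus no other solution has relative coordinates that are algebraic functions of some parameter $s$, or of $e^{s}$, or of an elliptic function of $s$. One can also look at the bodies separately.

\begin{THM}\label{T:bodies}
For generic masses, consider a planar solution with center of mass at rest in which each body moves on an algebraic curve. Then the solution is homographic, or the three bodies move on one fixed line.
\end{THM}

The masses are positive, and \emph{generic} means that $m_2/m_1$ and $m_3/m_1$ are algebraically independent over $\Q$. The excluded mass ratios therefore lie on countably many algebraic curves. Our proof does not cover them, so it says nothing about the figure eight orbit of equal masses \cite{CM}. Nor does it treat spatial motions, or orbits that are algebraic only in a rotating frame.

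Theorem \ref{T:main} is a counterpart of Jouanolou's theorem \cite{Jo} on generic foliations of the projective plane. We follow the scheme of Coutinho and Pereira \cite{CP}: an algebraic solution must contain a special point, and irreducibility allows one to carry that point to a convenient degenerate system. We use isotropic coordinates and orders of growth as in \cite{HM,AK}. Valuations on the masses were applied to central configurations in \cite{JL,LL}. The final obstructions are periods in complex time, in the tradition of Poincar\'e \cite{Po} and Ziglin \cite{Zi}.

\subsection{Organization of the paper}
Section \ref{S:orbits} introduces algebraic orbits and recalls the Kepler problem. In Section \ref{S:degeneration} we locate the special point and use it to let two masses tend to zero without the two light bodies merging. In Section \ref{S:limits} we exclude the three possible limits and prove the theorems.

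\section{Algebraic orbits of the three-body problem}\label{S:orbits}

\subsection{Isotropic coordinates}
We write a plane vector $(a,b)$ as $(z,w)=(a+\sqrt{-1}\,b,\,a-\sqrt{-1}\,b)$, and indicate these components by superscripts when necessary. Throughout, $(i,j,l)$ is a cyclic permutation of $(1,2,3)$. The \emph{sides} are $X_i=q_j-q_l=(z_i,w_i)$. Put $k_i=r_i^{-3}$, $F_i=k_iX_i$ and $M=m_1+m_2+m_3$. Newton's equations are
\begin{equation}\label{E:newton}
X_i''=-MF_i+m_i(F_1+F_2+F_3),\qquad \sum X_i=0,\qquad r_i^2=z_iw_i .
\end{equation}
We allow complex solutions, with $z_i,w_i$ independent and either sign of $r_i$. Let $\Delta=z_2w_3-z_3w_2$ and $J_i=z_iw_i'-z_i'w_i$. Then
\begin{align}
J_i'&=m_i\Delta\,(k_j-k_l),\label{E:J}\\
(z_2z_3'-z_3z_2')'&=\sum_i m_iz_jz_l(k_j-k_l),\label{E:wronski}
\end{align}
and \eqref{E:wronski} also holds with $w$ in place of $z$.

\subsection{Algebraic orbits and exact forms}

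\begin{dfn}
An \emph{algebraic orbit} is a function field $\mathcal F$ of one variable over $\C$, with a nonzero $\C$-derivation $f\mapsto f'$ and nonzero elements $z_i,w_i,r_i$ satisfying \eqref{E:newton}. Its \emph{shape} is $(\sigma_z,\sigma_w)=(z_2/z_1,w_2/w_1)$.
\end{dfn}

The form $dt=df/f'$ is meromorphic on the compact Riemann surface of $\mathcal F$. A meromorphic form is \emph{exact} if it has a meromorphic primitive, or equivalently if all its periods vanish. An exact form has no residues, and it is zero if it has at most simple poles. Exactness is unaffected by finite covers and by Galois conjugation. Hence, if $\theta_1+\theta_2$ is exact and $\pm(\theta_1-\theta_2)$ is one of its conjugates, then $\theta_1$ and $\theta_2$ are exact. We call this \emph{separating signs}.

For $x=(z,w)$ let $K(x)=x/r^3$, where $r^2=zw$. Along any motion with $J=zw'-z'w\ne0$ we have
\begin{equation}\label{E:kinematic}
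K(x)\,dt=\frac2J\,\bigl(-d(z/r),\ d(w/r)\bigr).
\end{equation}

\begin{lemma}\label{L:theta}
Suppose that a solution of \eqref{E:newton} and its velocities are single valued along a loop $\gamma$. Then $m_i^{-1}\oint_\gamma F_i\,dt$ does not depend on $i$. If $J_i$ has no zero on $\gamma$, this vector equals $(-2\oint_\gamma\Theta_i^z,\,2\oint_\gamma\Theta_i^w)$, where
\[
\Theta_i=\frac{X_i\,\Delta\,(k_j-k_l)}{r_iJ_i^2}\,dt .
\]
\end{lemma}
\begin{proof}
Integrate \eqref{E:newton} along $\gamma$. For the second assertion, integrate \eqref{E:kinematic} by parts and use \eqref{E:J}.
\end{proof}

\subsection{The Kepler problem}\label{S:kepler}
A solution of $x''=-K(x)$ has constant $h=z'w'/2-1/r$ and constant $J$, and
\begin{equation}\label{E:radial}
(r^2)''=\frac2r+4h,\qquad r'^2=\frac2r+2h+\frac{J^2}{4r^2}.
\end{equation}
In Levi-Civita's variables $z=u^2$, $w=v^2$, $r=uv$, $dt=r\,d\tau$, it satisfies
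\begin{equation}\label{E:LC}
\ddot u=hu/2,\qquad \ddot v=hv/2,\qquad 2\dot u\dot v=1+huv,
\end{equation}
where the dot is $d/d\tau$. If $h=0$, then $u,v$ have degree one in $\tau$ and $dt$ is exact. If $h\neq0$, then $e^{\sqrt{2h}\tau}$ is an algebraic function of $z$, and $r+1/(2h)$ is a linear combination of $e^{\pm\sqrt{2h}\tau}$. In that case $d\tau$ has only simple poles and $dt+d\tau/(2h)$ is exact, so $dt$ is not exact.

For a perturbed equation $x''=-cK(x)+P$ with $c$ constant, the differentials of $z'w'-2c/r$, of $J$ and of $Jz'-2cz/r$ are
\begin{equation}\label{E:forms}
\theta_h=P^w dz+P^z dw,\qquad \theta_J=(zP^w-wP^z)\,dt,\qquad \theta_L=z'\theta_J+JP^z\,dt .
\end{equation}

\section{Degeneration of an algebraic orbit}\label{S:degeneration}

From now on the masses are generic, and $\mathcal F$ is an algebraic orbit whose shape is not constant. Our aim is a contradiction.

\subsection{The special shapes}

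\begin{prop}\label{P:special}
At some point of the Riemann surface of $\mathcal F$, the values of $(z_1:z_2:z_3)$, $(w_1:w_2:w_3)$ and $(r_1:r_2:r_3)$ satisfy one of the following conditions, up to relabelling the bodies and exchanging $z$ with $w$.
\begin{enumerate}
\item $\sigma_z,\sigma_w\in\{0,-1\}$.
\item $\sigma_z=-1$ and $\sigma_w=m_2/m_1$.
\item No $z_i$ or $w_i$ vanishes, and
\begin{equation}\label{E:special}
\sum_i \frac{m_i(k_j-k_l)}{z_i}=\sum_i \frac{m_i(k_j-k_l)}{w_i}=0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
At a point with local parameter $\xi$, put $|f|=e^{-\ord f}$, $T=|\xi\,dt/d\xi|$, $Z=\max|z_i|$ and $W=\max|w_i|$. The sum of $\log(ZW)$ over all points is $\deg\sigma_z+\deg\sigma_w>0$. Choose a point with $ZW>1$.

For $f\ne0$ we have $|f'|\le|f|/T$, with equality unless $|f|=1$. Therefore
\begin{equation}\label{E:free}
|f''|<|f|/T^2\quad\Longrightarrow\quad |f|\in\{1,T\}.
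\end{equation}
The Wronskian $\omega_z=z_2z_3'-z_3z_2'$ equals $z_i^2(z_j/z_i)'$ for each $i$. Taking $|z_i|=Z$ gives $|\omega_z'|<Z^2/T^2$. Likewise $|\omega_w'|<W^2/T^2$.

If some $|z_i|$ is less than $Z$ and some $|w_j|$ is less than $W$, we are in case (1).

Suppose that $|z_3|<Z$ and that all $|w_i|$ equal $W$. Then $|k_3|>|k_1|=|k_2|$, and by \eqref{E:wronski} the coefficient of $k_3$ in $\omega_w'$ is $w_3(m_2w_1-m_1w_2)$. If (2) fails, it follows that $|k_3|<T^{-2}$. By \eqref{E:newton}, $|w_i''|\le W|k_3|$ and $|z_i''|\le|z_3k_3|$. So \eqref{E:free} gives $|z_3|,Z,W\in\{1,T\}$. As $ZW>1$, we get $T>1$, $|z_3|=1$ and $W\le T$. But then $|k_3|\ge T^{-3/2}>T^{-2}$, a contradiction.

Finally suppose that all $|z_i|$ equal $Z$ and all $|w_i|$ equal $W$. If, say, the first sum in \eqref{E:special} is not zero, then $|\omega_z'|=Z^2(ZW)^{-3/2}$, so $(ZW)^3>T^4$. Now \eqref{E:newton} and \eqref{E:free} give $Z,W\in\{1,T\}$, and hence $Z=W=T>1$. Then $|\omega_z'|=1/T$. This says that $d\omega_z$ has a simple pole, which is impossible.
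\end{proof}

\subsection{Moving the masses}
We keep this labelling and rescale time so that $m_1=1$. Let $(\sigma_z^0,\sigma_w^0)\in\C^2$ be the shape at the point just found. Let $\Pu$ be the field of convergent Puiseux series in $\e$. The symbols $O$, $o$ and $\asymp$ refer to $\e\to0$.

\begin{prop}\label{P:masses}
There is a field isomorphism $\C\to\Pu$ under which $m_2\asymp m_3\asymp\e$ and $\sigma_z^0,\sigma_w^0$ are bounded.
\end{prop}

\begin{proof}
Both fields are algebraically closed and have the cardinality of the continuum. Hence any embedding into $\Pu$ of a finitely generated subfield of $\C$ extends to an isomorphism. In case (2), and whenever $\sigma_z^0,\sigma_w^0$ are algebraic numbers, send $(m_2,m_3)$ to $(\e,\pi\e)$. It remains to treat case (3) with a shape that is not algebraic.

Suppose that $\sigma_z^0\ne\sigma_w^0$. Since $1/z_i=w_i/r_i^2$, condition \eqref{E:special} says that the vector $\bigl(m_i(k_j-k_l)/r_i^2\bigr)_i$ is orthogonal to $(z_i)$ and $(w_i)$. So its entries are equal. They are nonzero, for otherwise $k_1=k_2=k_3$, and the relations
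\begin{equation}\label{E:shape}
\sigma_z\sigma_w=r_2^2/r_1^2,\qquad (1+\sigma_z)(1+\sigma_w)=r_3^2/r_1^2
\end{equation}
would make the shape algebraic. Thus $m_i$ is proportional to $r_i^2/(k_j-k_l)$, and in particular $r_2/r_1$, $r_3/r_1$ are algebraically independent. Send $(r_1:r_2:r_3)$ to $(\pi:1+\e:1)$. Then $m_2\asymp m_3\asymp\e$, and the shape is bounded by \eqref{E:shape}.

Suppose that $\sigma_z^0=\sigma_w^0$. We may write $r_i=\pm z_i$, with fixed signs and $(z_1,z_2,z_3)=(1,\sigma,-1-\sigma)$. Then $\sigma^0_z$ is a transcendental root of
\[
G_1+m_2G_2+m_3G_3=0,\qquad G_i=(k_j-k_l)/z_i\in\Q(\sigma).
\]
This equation is linear in $m_2,m_3$, so it becomes irreducible after removing a factor in $\Q(\sigma)$. All its transcendental roots are therefore conjugate over $\Q(m_2,m_3)$. Define $\sigma_*$ by $z_2/z_3=1$ if $r_2/z_2=r_3/z_3$, and by $z_2/z_3=e^{\pi\sqrt{-1}/3}$ otherwise. At $\sigma_*$ we have $k_2=k_3\ne k_1$, so $G_1=0$ and $G_2+\pi G_3\neq0$ there. Hence $G_1+\e G_2+\pi\e G_3$ has a nonconstant root in $\Pu$ tending to $\sigma_*$. Send $(m_2,m_3)$ to $(\e,\pi\e)$ and $\sigma_z^0$ to this root.
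\end{proof}

\subsection{The limit system}\label{S:limit}
We now regard $\mathcal F$ as a function field over $\Pu$. Let $\Phi(\sigma_z,\sigma_w)=0$ be the irreducible equation of the shape, scaled to have a finite nonzero limit $\Phi_0$. By Proposition \ref{P:masses}, $\Phi_0$ has a zero in $\C^2$, so it is not constant. After exchanging $z$ and $w$ if necessary, it involves $\sigma_w$.

By the Newton--Puiseux theorem, $\mathcal F$ then embeds in the field of Puiseux series in $\e$ whose coefficients are algebraic functions of $\sigma_z$, in such a way that $\sigma_w$ is bounded. The derivation becomes $\sigma_z'\,d/d\sigma_z$. After finitely many steps the Newton--Puiseux algorithm reaches a simple root, to which the implicit function theorem applies. So the series of $z_i,w_i,r_i,\sigma_z'$ have their coefficients in the function field of one compact Riemann surface $C$, and converge for small $\e$, locally uniformly off a finite subset of $C$. All loops below avoid this subset and the zeros of the leading coefficients. For small $\e$ we thus have solutions of \eqref{E:newton} which are single valued, with their velocities, along any given loop of $C$.

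The three $z_i$ have the same order in $\e$. The scaling symmetries of \eqref{E:newton} allow us to make this order zero, and that of $\sigma_z'$ as well. Since $\sigma_w$ is bounded, after exchanging bodies $2$ and $3$ if necessary we have
\[
w_1\asymp w_2\asymp N,\qquad w_3\asymp\lambda N,
\]
where $N,\lambda$ are powers of $\e$ and either $\lambda=1$ or $\lambda\to0$. Put
\[
x_1=(z_1,w_1/N),\qquad x_2=(z_2,w_2/N),\qquad x_3=(z_3,w_3/(\lambda N)).
\]
With $\mu=m_2/(1+m_2)$, $D=\diag(1,\lambda)$ and $D^*=\diag(\lambda,1)$, equations \eqref{E:newton} take the Jacobi form
\begin{equation}\label{E:system}
\begin{aligned}
x_3''&=-\delta_3K(x_3)+\eta D^*\bigl(K(x_1)+K(x_2)\bigr), & x_2&=y-\mu Dx_3,\\
y''&=-\delta\bigl((1-\mu)K(x_2)-\mu K(x_1)\bigr), & x_1&=-y-(1-\mu)Dx_3 .
\end{aligned}
\end{equation}
Here $\delta_3=(1+m_2)(\lambda N)^{-3/2}$, $\delta=MN^{-3/2}$ and $\eta=m_3\lambda^{-1}N^{-3/2}$, so that
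\begin{equation}\label{E:sizes}
\mu\asymp\e,\qquad \delta\asymp\lambda^{3/2}\delta_3,\qquad \eta\asymp\e\lambda^{1/2}\delta_3,\qquad \lambda\eta\asymp\e\delta .
\end{equation}
As $x_3''$ is bounded and $\eta=o(\delta_3)$, the parameter $\delta_3$ is bounded. There are three possibilities:
\begin{itemize}
\item[(A)] $\delta_3\to1$ and $\lambda=1$;
\item[(B)] $\delta_3\to1$ and $\lambda\to0$;
\item[(C)] $\delta_3\to0$.
\end{itemize}

\section{Non-existence of the limits}\label{S:limits}

We keep the letters $x_i=(z_i,w_i)$, $r_i$ and $dt$ for the limits on $C$ of the normalized quantities. None of the $z_i,w_i$ is zero, and \emph{no two of the $z_i$ are proportional}. A limit of forms without periods has no periods. In particular, the forms \eqref{E:forms} are exact on $C$ for
\begin{equation}\label{E:perturbation}
x=x_3,\qquad P=\lim D^*\bigl(K(x_1)+K(x_2)\bigr).
\end{equation}

\subsection{Two Kepler motions}

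\begin{prop}\label{P:A}
Case \textup{(A)} does not occur.
\end{prop}

\begin{proof}
Write $-x_3=(z,w)$ and $x_2=(Z,W)$. These are Kepler motions, with data $r,h,J,\tau,u,v$ and $R,H,\tilde J,\vs,U,V$ as in \S\ref{S:kepler}. The ratio $Z/z$ is not constant, and $r_1^2=(Z-z)(W-w)$. The forms \eqref{E:forms} are exact for
\[
P=\frac{(Z-z,\,W-w)}{r_1^3}-\frac{(Z,W)}{R^3},
\]
and the same holds with the two motions exchanged. We call the two terms of $P$ direct and indirect. Note that
\[
\theta_J=(zW-wZ)(r_1^{-3}-R^{-3})\,dt .
\]

\smallskip
\noindent\textbf{1. If $J\tilde J\neq0$, then $z$ and $W$ have no common zero with $\tau,\vs$ finite.}
At such a point $u,V$ have simple zeros in $\tau,\vs$, while $v,U,r_1$ do not vanish. Since $r\,d\tau=R\,d\vs$, the variable $\tau$ is a holomorphic function of $\vs$ with nonzero derivative. The polar part of $\theta_J$ is that of $wV^{-2}d\vs$. By \eqref{E:LC}, $d^2V/d\vs^2$ vanishes at the point. So the residue is a nonzero multiple of $dw/d\vs\ne0$, a contradiction. The same holds for $w$ and $Z$.

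\smallskip
\noindent\textbf{2. The case $R=\kappa r$, with $\kappa$ constant and $r$ not constant.}
Equations \eqref{E:radial} give $\kappa^3=1$, $H=\kappa^2h$ and $\tilde J=\pm\kappa^2J$. As $d\log(w/z)=J\,dt/r^2$, we get $d\log(W/Z)=\pm d\log(w/z)$. Since $Z/z$ is not constant, $J\neq0$ and the sign is minus. Thus $Z/w$ and $W/z$ are constant. By \S\ref{S:kepler}, $r$ vanishes at some finite $\tau$. This contradicts Step 1.

\smallskip
\noindent\textbf{3. The case $R=\kappa r$, with $\kappa$ and $r$ constant.}
Now $(z'/z)^2=-r^{-3}$ and $(Z'/Z)^2=-R^{-3}$. So $dz/z=\nu\,dZ/Z$ with $\kappa^3=\nu^2$ and $\nu\ne1$, and residues show that $\nu\in\Q$. Write
\[
Z=\kappa\xi z,\quad W=\kappa w/\xi,\quad \alpha=\frac{\nu}{1-\nu},\quad Q=\frac{r_1^2}{r^2}=1+\kappa^2-\kappa(\xi+\xi^{-1}).
\]
Then $z$ is proportional to $\xi^\alpha$, and $\theta_L$ is proportional to $z(zP^w-3wP^z)\,dt$. The direct parts of $\theta_L$ for the two bodies are proportional to $\xi^{\alpha-1}fQ^{-3/2}d\xi$, where $f$ is
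\[
f_1=\kappa\xi^{-1}+2-3\kappa\xi\qquad\text{or}\qquad f_2=3-2\kappa\xi-\xi^2 .
\]
If $\nu=-1$, then $\alpha=-1/2$. The form given by $f_1$ has a simple pole at $\xi=0$, while the indirect part has only half-integer powers of $\xi$. This is a contradiction.

Hence $\nu^2\ne1$ and $\kappa^2\ne1$. So $Q$ has simple zeros, and separating signs shows that both direct parts are exact. The form $d(\xi^{\alpha+n}Q^{-1/2})$ corresponds to
\[
f=e_n=\xi^n\bigl((\alpha+n)Q+\kappa(\xi-\xi^{-1})/2\bigr).
\]
We have
\begin{align*}
e_0+(\alpha+\tfrac12)f_1&=(\alpha\kappa^2+3\alpha+1)-\kappa(4\alpha+1)\xi,\\
e_1-\kappa(\alpha+\tfrac12)f_2&=-\kappa(4\alpha+3)+\bigl(\alpha+1+(3\alpha+2)\kappa^2\bigr)\xi .
\end{align*}
The determinant of these two polynomials is
\[
(\kappa^2-1)\bigl(\alpha(3\alpha+2)\kappa^2-(3\alpha+1)(\alpha+1)\bigr).
\]
If it vanished, $\kappa^6=\nu^4$ would give $\nu^7(\nu+2)^3=(2\nu+1)^3$. A rational root of this equation must be $\pm1$. So the determinant is nonzero, and $f_1,f_2,e_0,e_1$ span $\langle\xi^{-1},1,\xi,\xi^2\rangle$.

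Put $\vartheta_\beta=\xi^{\beta-1}Q^{-1/2}d\xi$. Taking $f=Q$ and $f=\xi Q$, we see that $\vartheta_\alpha$ and $\vartheta_{\alpha+1}$ are exact. The recurrence
\[
d(\xi^\beta Q^{1/2})=\beta(1+\kappa^2)\vartheta_\beta-\kappa(\beta+\tfrac12)\vartheta_{\beta+1}-\kappa(\beta-\tfrac12)\vartheta_{\beta-1}
\]
then yields an exact $\vartheta_\beta$ with $|\beta|\le1/2$. But this nonzero form has at most simple poles.

\smallskip
\noindent\textbf{4. Reduction to two parabolas.}
We may now assume that $R/r$ is not constant. By \S\ref{S:kepler}, $h=0$ if and only if $H=0$. If both are nonzero, the exact form $d\tau/h-d\vs/H$ has only simple poles. It then vanishes, and $R/r=d\tau/d\vs$ is constant. So $h=H=0$, and after a complex rotation
\[
z=\frac{(\tau+a)^2}2,\quad w=\frac{(\tau-a)^2}2,\quad Z=\frac{\ell(\vs+b)^2}2,\quad W=\frac{(\vs-b)^2}{2\ell},
\]
with $r=(\tau^2-a^2)/2$ and $R=(\vs^2-b^2)/2$. The point $(\tau,\vs)$ describes a component $E$ of a cubic
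\[
\tau^3-3a^2\tau=\vs^3-3b^2\vs+e .
\]
A line contained in this cubic is $\vs=\zeta_0\tau$, with $\zeta_0^3=1$, $e=0$ and $b=\pm\zeta_0a$. On it $R/r$ is constant. So $E$ is the whole cubic, with $e\ne0$, or a conic residual to such a line, with $a\ne0$.

At a point at infinity of $E$ we have $\vs=\zeta\tau+O(\tau^{-1})$, with $\zeta^3=1$. Put $\kappa=\zeta^2$ and $c=\ell+1/\ell$. Then $R/r=\kappa+O(\tau^{-2})$, and
\[
p:=\frac{Zr}{zR}=\ell\Bigl(1+\frac{2(b/\zeta-a)}{\tau}+O(\tau^{-2})\Bigr).
\]
The limit of $r_1^2/r^2$ is $2-c$ if $\zeta=1$, and $-\kappa(1+c)$ otherwise. Call the point \emph{good} if this limit is nonzero. At a good point $\theta_J=(g(p)+O(\tau^{-2}))\,d\tau$, where
\[
g(p)=\kappa(p^{-1}-p)\Bigl(\bigl(1+\kappa^2-\kappa(p+p^{-1})\bigr)^{-3/2}-1\Bigr).
\]
Also $z'\sim2/\tau$ and $P^zdt=O(\tau^{-2})\,d\tau$. The residues of $\theta_L$ and $\theta_J$ therefore give
\begin{equation}\label{E:infinity}
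g(\ell)=0,\qquad (b-\zeta a)\,\frac{dg}{dp}(\ell)=0 .
\end{equation}
A zero of $g$ is simple unless both factors vanish, which requires $\ell=-1$ and $\zeta\ne1$. If $r_1\notin\C(E)$, then \eqref{E:infinity} holds for both signs of the square root. Hence, at a good point,
\begin{equation}\label{E:alternative}
b=\zeta a,\qquad\text{or else}\qquad \ell=-1,\ \ \zeta\neq1,\ \ r_1\in\C(E).
\end{equation}

We show that $r_1\notin\C(E)$ when $\ell=-1$ and $b=a\ne0$. In this case $r_1^2$ defines the four lines
\[
\vs+a=\pm\sqrt{-1}\,(\tau+a),\qquad \vs-a=\pm\sqrt{-1}\,(\tau-a).
\]
None meets $E$ at infinity. Their finite intersection points are $\pm(a,a)$ and $\pm\sqrt{-1}\,(a,-a)$. If $E$ is the cubic, then $e\neq0$, so it contains neither of the first two and at most one of the last two. Some line thus meets $E$, with total multiplicity three, away from the other lines. If $E$ is the conic $\tau^2+\tau\vs+\vs^2=3a^2$, it contains neither of the last two, and the lines are transverse to it at the first two. In both cases $r_1^2$ has a zero of odd order.

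\smallskip
\noindent\textbf{5. $E$ is the cubic.}
All three values of $\zeta$ occur. If $\ell\ne\pm1$, then \eqref{E:infinity} gives first $(2-c)^3=1$ and then $(-1-c)^3=1$. But two cube roots of unity cannot differ by $3$. If $\ell=1$, then \eqref{E:alternative} at the two points with $\zeta\ne1$ gives $a=b=0$. If $\ell=-1$, it gives $b=a$ at $\zeta=1$, and then $a=b=0$ by the last paragraph.

So $z=w=\tau^2/2$, $Z=W=\ell\vs^2/2$ and $r_1=\pm(Z-z)$. There is a point of $E$ with $\ell\vs^2=\tau^2\ne0$. At this point $Z'\ne z'$, and $\theta_h$ has the polar part of $\pm2\,dz/(Z-z)^2$. Its residue is a nonzero multiple of
\[
z''Z'-z'Z''=8\ell(\tau^3-\vs^3)/(\tau\vs)^4\ne0 .
\]

\smallskip
\noindent\textbf{6. $E$ is a conic.}
Its points at infinity are those with $\zeta\ne\zeta_0$. If $b=-\zeta_0a$, the point $(-a,b)\in E$ contradicts Step 1. So $b=\zeta_0a$, and the first alternative of \eqref{E:alternative} fails at both points. If one of them has $\zeta=1$, it is not good. Then $\ell=1$, and the other point violates \eqref{E:alternative}. Hence $\zeta_0=1$ and $b=a$. By the end of Step 4, neither point is good, that is, $\ell$ is a primitive cube root of unity.

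The expansion of $p$ now shows that $r_1^2/r^2=(Z/z-1)(W/w-1)$ has a simple zero at infinity. Separating signs in $\theta_h$, we find that $(dz/Z+dw/W)/R$ is exact. Rescale so that $a=1$. Near $(-1,-1)$, with $s=\tau+1$, we have $\vs+1=-s+s^2/3+\cdots$, and
\[
\frac{dz}{Z}=\frac{2}{\ell s}\Bigl(1+\frac{2s}3+\cdots\Bigr)ds,\qquad
\frac{dw}{W}=(-\ell+\cdots)\,ds,\qquad R=s\Bigl(1+\frac s6+\cdots\Bigr).
\]
The residue is $1/\ell-\ell\ne0$. This completes the proof.
\end{proof}

\subsection{One Kepler motion}

\begin{prop}\label{P:B}
Case \textup{(B)} does not occur.
\end{prop}

\begin{proof}
Here $\delta,\eta\to0$. The limit $x_3$ is a Kepler motion, and $x_2=y=(a,b)$ satisfies $y''=0$. The form $dt$ is exact. This is clear if the limit $y$ is not constant. Otherwise the exact forms $d(y')/\delta$ tend to $-K(y)\,dt$, a nonzero constant multiple of $dt$.

So $x_3$ is parabolic. With $z_3=u^2$, the form $dt$ is proportional to $u(u-c)\,du$, where $c=0$ exactly when $J_3=0$. Being affine in $t$, each of $a,b$ is a nonzero constant or a cubic in $u$ without linear term.

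In \eqref{E:perturbation} we have $P^z=0$ and $P^w=f_a+f_{a+u^2}$, where $f_A$ denotes a branch of $b^{-1/2}A^{-3/2}$. By \eqref{E:forms}, $u^nP^wdu$ is exact for $n=1,3,4$. The polynomials $a$ and $a+u^2$ have no common nonzero root, and one of them is not a monomial. Having no linear term, it has a simple nonzero root. We may therefore separate signs:
\[
uf\,du,\quad u^3f\,du,\quad u^4f\,du\quad\text{are exact for } f=f_a \text{ and } f=f_{a+u^2}.
\]

Choose primitives $g_1,g_3,g_4\in\C(u)f$. With $\partial=u\,d/du$, the function $\varphi=ug_1/6-g_3/(2u)+g_4/(3u^2)$ satisfies
\[
(\partial-1)(\partial+1)(\partial+2)\varphi=u^3f .
\]
Suppose that $f$ has a pole of order $s\in\frac12\mathbb N$ at a point of $\C^*$. Then $\varphi$ is not holomorphic there and has order $3-s$. Thus $s\notin\{1,2,3\}$, and the rational function $\varphi/(u^3f)$ has a triple zero at that point. This function has no poles in $\C^*$.

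Let $f$ behave like $u^{-s_0}$ at $0$ and like $u^{-s_\infty}$ at $\infty$. At each of these two points, the exponent of $\varphi$ is that of $u^3f$ or belongs to $\{1,-1,-2\}$. If $f$ has $n$ distinct poles in $\C^*$, we conclude that
\begin{equation}\label{E:count}
3n\le p_0+p_\infty,\qquad p_0\le\max(0,5-s_0),\qquad p_\infty\le\max(0,s_\infty-2),
\end{equation}
where $p_0,p_\infty$ are the pole orders of $\varphi/(u^3f)$. Moreover $p_\infty=0$ if $s_\infty\notin\mathbb Z$. There are four cases.

\smallskip
\noindent\textbf{1. Both $a$ and $b$ are constant.} Then $u^4f_{a+u^2}\,du$ has a nonzero residue at infinity.

\smallskip
\noindent\textbf{2. Exactly one is constant.} Take $f=f_A$ with $A$ not a monomial. Then $s_\infty=9/2$. Either $A(0)\ne0$ and $n\ge2$, or $s_0=3$ and $n=1$. Both contradict \eqref{E:count}.

\smallskip
\noindent\textbf{3. They are non-proportional cubics.} Take $f=f_a$, so that $s_\infty=6$. The cubics have no common root. Their nonzero roots are simple, since $s\neq1,3$. So either $n=6$, or $n\ge3$ and $s_0\ge1$. Again \eqref{E:count} fails.

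\smallskip
\noindent\textbf{4. They are proportional cubics.} Since $s\ne2$, the cubic $a$ has no simple nonzero root. Hence $c=0$, and $a,b,t$ are multiples of $u^3$ for a suitable origin of $t$. Take two lifts to $C$ of a multiple of a large circle in $u$, on which $f_{a+u^2}$ has opposite signs. We compute $\Pi=\oint dt$ on them in two ways, for small $\e\neq0$.

First, $d(y^z/y^{z\prime})=dt-y^zy^{z\prime\prime}dt/(y^{z\prime})^2$, and $y''/\delta$ tends to a multiple of $t^{-2}$. So $\Pi=\delta(c_1+o(1))$, with the same $c_1\ne0$ on both loops.

Second, let $r,h,J$ be the radius, energy and angular momentum of $x_3$. Then $h,J\to0$ and $dh,dJ=O(\eta)$. Expand
\[
dt=\frac{dr}{\sqrt{2\delta_3/r+2h+J^2/(4r^2)}}=\sum_{m,n\ge0}c_{mn}h^mJ^{2n}r^{1/2+m-n}dr
\]
and integrate by parts. Up to $o(\eta)$, the period $\Pi$ is a nonzero constant times $\oint r^{5/2}dh$, hence a nonzero constant times $\eta\oint u^6P^wdu$. The function $u^6f_a$ is constant. The function $u^6f_{a+u^2}$ is a multiple of $(1+u_0/u)^{-3/2}$ with $u_0\ne0$, so it has a nonzero residue. Thus $\Pi=\eta(\pm c_2+o(1))$ with $c_2\ne0$, and the sign differs on the two loops. This contradicts the first computation.
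\end{proof}

\subsection{Free motions}

In case (C) the limits $x_i$ are affine functions of $t$, and $C$ is a finite cover of the $t$-line. Write $x_i'=(\alpha_i,\beta_i)$. We say that side $i$ is \emph{full} if $\alpha_i\beta_i\ne0$, \emph{of type $z$} if $\alpha_i\ne0=\beta_i$, \emph{of type $w$} if $\alpha_i=0\ne\beta_i$, and \emph{constant} otherwise. At most one $\alpha_i$ vanishes.

Let $\gamma$ be a loop in $C$, and let $\Mo$ be the continuation map of \eqref{E:system} along its projection to the $t$-line. We treat $\delta_3,\delta,\eta,\mu,\lambda$ as independent parameters. Then $\Mo$ is holomorphic in them and in the initial state, near their limit values, and it is the identity when $\delta_3=\delta=\eta=0$. For a coordinate $g$, write $[g]=g\circ\Mo-g$.

Our solution closes up along $\gamma$ after the time $\Pi=\oint_\gamma dt=o(1)$. So $\Mo$ moves it by the time $-\Pi$, and on this solution
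\begin{equation}\label{E:closing}
[g]=\int_0^{-\Pi}g'\,dt .
\end{equation}

Along every free motion $\oint K(x)\,dt=0$, by \eqref{E:kinematic} and continuity. Thus the velocities have no monodromy to first order in $\delta_3,\delta,\eta$. A force $f$ contributes $-\oint tf\,dt$ to the first order monodromy of a position. For the limits,
\begin{equation}\label{E:nu}
\oint_\gamma tK(x_i)\,dt=\nu_ix_i',\qquad
\nu_i=\begin{cases}\oint_\gamma dt/(\alpha_i\beta_ir_i)&\text{if side $i$ is full,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}

A \emph{large loop} is a closed lift of an even multiple of a large circle in $t$. On a large loop, $\nu_i\neq0$ for every full side.

\begin{lemma}\label{L:trivial}
For small $\delta$, and initial data near a free motion that is not full, the equation $x''=-\delta K(x)$ has trivial monodromy along a large loop.
\end{lemma}
\begin{proof}
Near a constant motion the solutions are holomorphic on the whole disc. Near a motion of type $z$, use $u=\sqrt z$ as independent variable. On the energy level $h$,
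\[
\frac{dt}{du}=\frac{2u}{z'},\qquad \frac{dz'}{du}=-\frac{2\delta}{z'w^{3/2}},\qquad \frac{dw}{du}=\frac{4(hu+\delta w^{-1/2})}{z'^2}.
\]
This system is regular at $u=0$. So $t,z,w$ are holomorphic on a large disc in $u$, where $t$ is close to a quadratic polynomial. Type $w$ is symmetric.
\end{proof}

On a simple closed curve of the $t$-line, call a function \emph{odd} if it changes sign after one turn, and \emph{regular} if it extends holomorphically inside. Every solution of a linear system with regular coefficients and odd forcing is the sum of an odd and a regular function. Such sums have no monodromy and zero integral over an even number of turns.

\begin{prop}\label{P:C}
Case \textup{(C)} does not occur.
\end{prop}

\begin{proof}
Call the limit \emph{crossed} if $\lambda=1$, sides $2$ and $3$ are full, and $z_2/w_3$ and $z_3/w_2$ are constant. When $\lambda=1$, bodies $2$ and $3$ play symmetric roles.

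\smallskip
\noindent\textbf{1. If side $3$ is full, the limit is crossed.}
By \eqref{E:closing} and \eqref{E:nu} for $x_3$, we have $\Pi=-\delta_3(\nu_3+o(1))$ on every loop.

Suppose that side $2$ is constant. On a large loop, \eqref{E:closing} gives $[y']\asymp\delta_3\delta$. But the holomorphic function $[y']$ vanishes for $\delta=0$ and for $\mu=0$, and $[y']/\delta$ vanishes for $\delta_3=\delta=\eta=0$. So $[y']=O(\mu\delta\delta_3)$, a contradiction.

Hence side $2$ is not constant, and \eqref{E:closing} for $y$ gives $\Pi=-\delta(\nu_2+o(1))$. It follows that $\lambda=1$ and that $\nu_2=\nu_3$ on every loop. So side $2$ is full. The two forms in \eqref{E:nu} have only simple poles and the same periods, so they coincide. Thus $z_2w_2$ is proportional to $z_3w_3$. As $z_2/z_3$ is not constant, the limit is crossed.

\smallskip
\noindent\textbf{2. If the limit is not crossed, no side is full.}
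Suppose first that $\lambda=1$. By Step 1, sides $2$ and $3$ are not full. If side $1$ is full, one of them has type $z$ and the other type $w$, so $\Delta$ has degree two in $t$. Then the exact form $\Delta(r_1^{-3}-r_2^{-3})\,dt$ has a nonzero residue at infinity.

Suppose that $\lambda\to0$ and that side $1$ or $2$ is full. Then $\beta_1=-\beta_2\ne0$. Since $r_1/r_2\notin\C(t)$, there is a large loop with $\nu_1\neq\nu_2$. On it the period of $\theta_J=z_3P^wdt$ is $\alpha_3\beta_2(\nu_2-\nu_1)$. So $\alpha_3=0$. Sides $1$ and $2$ are then both full, and on large loops $\nu_1=\pm\nu_2\ne0$, with both signs occurring.

On these loops $\Pi\asymp\delta$, by \eqref{E:closing} for $y$. By Lemma \ref{L:trivial}, $[x_3]$ and $[x_3']$ are divisible by $\eta$. Comparing with \eqref{E:closing}, we obtain
\[
\delta\delta_3\asymp[x_3^{z\prime}]=O(\eta\delta_3),\qquad
-\Pi(\beta_3+o(1))=[x_3^w]=\eta\bigl(\beta_2(\nu_1-\nu_2)+o(1)\bigr).
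\]
The first relation gives $\delta=O(\eta)$. The second, on a loop with $\nu_1=-\nu_2$, gives $\eta\asymp\delta$ and $\beta_3\ne0$. It then fails on a loop with $\nu_1=\nu_2$.

\smallskip
If no side is full, then $\beta_1=\beta_2=0$, and also $\beta_3=0$ when $\lambda=1$. Up to symmetry, the following three steps therefore cover all remaining limits.

\smallskip
\noindent\textbf{3. The limit is crossed, or $\lambda=1$ and sides $2,3$ have type $z$.}
In the crossed case take a small circle around the common zero of $z_2$ and $w_3$. In the other case take a simple closed curve enclosing the zeros of $z_2$ and $z_3$, but no zero of $z_1$. Let $\gamma$ be a closed lift of an even multiple of this curve. On it $K(x_2)$ and $K(x_3)$ are odd, and $K(x_1)$ is regular.

To first order in $\delta_3,\delta,\eta$, the solution and $K(x_1)$ are therefore sums of odd and regular functions. So $\Mo=\mathrm{id}+O(\delta^2)$ and $\Pi=O(\delta^2)$, and our solution satisfies $\oint_\gamma K(x_1)\,dt=O(\delta^2)$. By Lemma \ref{L:theta}, the components of $\delta^{-1}\oint_\gamma K(x_1)\,dt$ tend to those of $\oint_\gamma\Theta_3$, up to factors $\pm2$, where $\Theta_3$ is computed from the limits. These periods thus vanish.

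The limit of $J_3$ is a nonzero constant, $z_3,w_3$ span the affine functions, and the term of $\Theta_3$ containing $k_1$ is odd. Hence
\[
\oint_\gamma\frac{L\,\Delta\,dt}{r_3r_2^3}=0\qquad\text{for every affine function $L$ of $t$.}
\]
In the crossed case $\Delta\ne0$ at the center of the circle, and $L=z_2$ gives a simple pole there. In the other case $\Delta$ is a nonzero affine function. Choosing $L\Delta$ of degree one gives a simple pole at infinity, and no other singularity outside the curve. Either way we have a contradiction.

\smallskip
\noindent\textbf{4. $\lambda\to0$ and side $3$ has type $z$ or $w$.}
Suppose that side $3$ has type $z$, and choose $j\in\{1,2\}$ of type $z$. By Lemma \ref{L:theta}, the form $\Theta_3^z-\Theta_j^z$ of the unnormalized solution has no periods. Now $\Theta_j^z/\Theta_3^z\asymp\lambda$, and the leading term of $\Theta_3^z$ is proportional to
\[
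z_3^{3/2}(c_1z_1^{-3/2}+c_2z_2^{-3/2})\,dt,\qquad c_1c_2\ne0 .
\]
Separating signs, $(z_3/z_j)^{3/2}dt$ is exact. But it has a nonzero residue at infinity, because $z_3$ and $z_j$ have different zeros.

Suppose that side $3$ has type $w$. Then sides $1,2$ have type $z$, and the leading term of $\Theta_1^z-\Theta_2^z$ is
\[
w_3^{-3/2}(c_1z_1^{1/2}+c_2z_2^{1/2})\,dt,\qquad c_1c_2\ne0 .
\]
Each summand has a nonzero residue at infinity, so separating signs again gives a contradiction.

\smallskip
\noindent\textbf{5. Side $3$ is constant and sides $1,2$ have type $z$.}
Let $\gamma$ be a large loop. For $\delta=\eta=0$ and any small $\delta_3$, the solutions are regular, and $K(x_1),K(x_2)$ are odd. So $\Mo-\mathrm{id}$ lies in the ideal $(\delta,\eta)^2$. By Lemma \ref{L:trivial}, $[y]$ is also divisible by $\mu\delta$. Since $\mu\delta=O(\eta)$ by \eqref{E:sizes}, we get
\[
\Pi=O\bigl(|\mu\delta|(|\delta|+|\eta|)\bigr)=O(\delta\eta).
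\]
Both $x_3'$ and $x_3''$ tend to zero. So by \eqref{E:closing} the vector $\mathbf m=([x_3^w],[x_3^{w\prime}])$ is $o(\delta\eta)$.

On the other hand, $\mathbf m$ is divisible by $\eta$. It vanishes when $\delta=\delta_3=\lambda=0$, because $x_1,x_2$ are then free motions, for which only half-integer powers occur on $\gamma$. As $\lambda\eta=o(\delta)$, there are constant vectors $\mathbf a,\mathbf b$ such that
\begin{equation}\label{E:final}
\mathbf m=\eta\delta\,(\mathbf a+o(1))+\eta^2\delta_3\,(\mathbf b+o(1)).
\end{equation}
When $\lambda=1$ we have $\eta=o(\delta)$, and the second term can be omitted.

Each of $\mathbf a,\mathbf b$ is the monodromy of a double primitive of the corresponding term of $x_3^{w\prime\prime}$. It is nonzero exactly when this term contains $t^{-1}$ or $t^{-2}$. Its second entry is nonzero exactly when this term contains $t^{-1}$. Constants of integration contribute only odd or polynomial terms, and we ignore them.

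After constant rescalings, the limits are
\[
x_2=(s_2,1),\qquad -x_1=(s_1,c),\qquad s_2=t,\quad s_1=t+a,
\]
where $ac\ne0$, and $c=1$ if and only if $\lambda\to0$. The term of order $\delta$ in $y$ is $(-\frac43s_2^{3/2},\,4s_2^{1/2})$. It leaves $K^w(x_2)$ unchanged to first order. It changes $K^w(x_1)$ by a nonzero multiple of
\[
s_1^{-5/2}s_2^{1/2}(s_2-s_1/c).
\]
This expression begins with $t^{-1}$ if $c\ne1$, and with $t^{-2}$ if $c=1$. Hence $\mathbf a\ne0$, and \eqref{E:final} contradicts $\mathbf m=o(\delta\eta)$ when $\lambda=1$.

When $\lambda\to0$, the second entry of $\mathbf a$ is zero. Rescale further so that the limit of $x_3$ is $(a,1)$. The term of order $\eta$ in $x_3^w$ and the term of order $\eta\delta_3$ in $x_3^z$ are
\[
\phi=-4\bigl(s_2^{1/2}-s_1^{1/2}\bigr),\qquad \psi=-\tfrac85a^{-1/2}\bigl(s_2^{5/2}-s_1^{5/2}\bigr).
\]
Indeed $\phi''=s_2^{-3/2}-s_1^{-3/2}$ and $\psi''=\frac32a^{-1/2}\phi$. The term of order $\eta^2\delta_3$ in $x_3^{w\prime\prime}$ is then
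\[
\tfrac32s_1^{-5/2}\psi-\tfrac38a^{-3/2}\phi^2 .
\]
Its coefficient of $t^{-1}$ is $\pm(6-\frac32)a^{1/2}\ne0$. So $\mathbf a$ and $\mathbf b$ are linearly independent, and again \eqref{E:final} contradicts $\mathbf m=o(\delta\eta)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
A planar homographic solution is a fixed configuration multiplied by a solution of a Kepler problem \cite{Wi}, so its orbit is algebraic.

Conversely, take a solution with an algebraic orbit. There are no equilibria, so the analytic functions $z_i,w_i,r_i$ generate a field of transcendence degree one. Let $f$ be a nonconstant element of it. Each $X_i'$ equals $f'\,dX_i/df$, and the kinetic energy relative to the center of mass is not identically zero. The energy integral therefore shows that $f'^2$ belongs to this field. Adjoining $f'$, we obtain an algebraic orbit $\mathcal F$.

If its shape were not constant, Section \ref{S:degeneration} would produce a limit of type (A), (B) or (C). This is excluded by Propositions \ref{P:A}, \ref{P:B} and \ref{P:C}. Hence $z_2/z_1$ is constant, which means that the solution is homographic. \qed

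\subsection{Proof of Theorem \ref{T:bodies}}
Put the center of mass at the origin. By Theorem \ref{T:main}, we may assume that the orbit is not algebraic. Then $(q_1,q_2)$ is Zariski dense in a product $C_1\times C_2$ of irreducible curves. The map $(q_1,q_2)\mapsto m_1q_1+m_2q_2=-m_3q_3$ sends this surface into a curve. So all tangent lines of $C_1$ and $C_2$ are parallel, and the three bodies move on parallel lines.

If these lines did not all coincide, a body on an outermost one would have a nonzero acceleration normal to it. Hence the motion takes place on one line. \qed

\begin{thebibliography}{99}

\bibitem{AK} A. Albouy and V. Kaloshin, \emph{Finiteness of central configurations of five bodies in the plane}, Ann. of Math. (2) \textbf{176} (2012), 535--588.

\bibitem{BW} D. Boucher and J.-A. Weil, \emph{Application of J.-J. Morales and J.-P. Ramis' theorem to test the non-complete integrability of the planar three-body problem}, IRMA Lect. Math. Theor. Phys. \textbf{3} (2003), 163--177.

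\bibitem{Br} H. Bruns, \emph{\"Uber die Integrale des Vielk\"orper-Problems}, Acta Math. \textbf{11} (1887), 25--96.

\bibitem{CM} A. Chenciner and R. Montgomery, \emph{A remarkable periodic solution of the three-body problem in the case of equal masses}, Ann. of Math. (2) \textbf{152} (2000), 881--901.

\bibitem{CP} S. C. Coutinho and J. V. Pereira, \emph{On the density of algebraic foliations without algebraic invariant sets}, J. Reine Angew. Math. \textbf{594} (2006), 117--135.

\bibitem{HM} M. Hampton and R. Moeckel, \emph{Finiteness of relative equilibria of the four-body problem}, Invent. Math. \textbf{163} (2006), 289--312.

\bibitem{JL} A. Jensen and A. Leykin, \emph{Smale's 6th problem for generic masses}, arXiv:2301.02305.

\bibitem{Jo} J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{LL} K. Liu and Y. Liu, \emph{Generic finiteness of planar central configurations in the Newtonian $N$-body problem}, arXiv:2612.21783.

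\bibitem{Mo} R. Moeckel, \emph{A computer-assisted proof of Saari's conjecture for the planar three-body problem}, Trans. Amer. Math. Soc. \textbf{357} (2005), 3105--3117.

\bibitem{Po} H. Poincar\'e, \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, vol. I, Gauthier-Villars, 1892.

\bibitem{Su} \emph{The simplest complexity: The story of the three-body problem}, arXiv:2510.18848.

\bibitem{Ts} A. Tsygvintsev, \emph{The meromorphic non-integrability of the three-body problem}, J. Reine Angew. Math. \textbf{537} (2001), 127--149.

\bibitem{Wi} A. Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press, 1941.

\bibitem{Zi} S. L. Ziglin, \emph{Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics. I}, Funct. Anal. Appl. \textbf{16} (1982), 181--189.

\end{thebibliography}

\end{document}
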